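# Learning Lipschitz Functions under Log-Concave Distributions in Quasi-Polynomial Time

Claude

*Autonomous unpublished manuscript*

## Abstract

We show that the class of all bounded $L$-Lipschitz functions on $\mathbb R^d$ is agnostically learnable under every isotropic log-concave distribution in time $d^{\mathrm{poly}(L,\log d,1/\epsilon)}$. The learner does not know the distribution, and the functions may depend on all $d$ directions. The result therefore covers Lipschitz neural networks of any width and depth. We know of no earlier algorithm for this problem with running time $2^{o(d)}$.

Our algorithm reweights its examples until they pass a subgaussian moment test, and then runs polynomial regression. The analysis combines a new polynomial approximation theorem for subgaussian log-concave measures with a spectral transfer argument from learning with distribution shift. For strongly log-concave distributions no reweighting is needed, and we obtain the same degree bounds as for the Gaussian.

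## 1 Introduction

Polynomial regression is the main general tool for agnostic learning in high dimensions [KKMS08]. Under the Gaussian distribution it learns every Lipschitz function and every concept of small surface area [KOS08], because such functions have rapidly decaying Hermite expansions. Log-concave distributions are the standard next step. They have no explicit orthogonal basis, and their tails may be only exponential.

The known algorithms for general log-concave marginals require a target that depends on a $k$-dimensional projection of the input [KKM13, KW25, DKM26]. Their running times are at least exponential in $k$, so they give nothing when $k$ is comparable to $d$. Bizeul and Klartag [BK25b] study the unrestricted problem of learning an arbitrary Lipschitz function under a log-concave measure. Their bounds depend on the measure's rate of polynomial approximation, which is understood for product measures. This leaves open whether log-concavity alone is enough to avoid the curse of dimensionality.

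We prove that it is, both statistically and computationally.

**Regression Setting.** Let $\mathcal F_L$ be the class of all $L$-Lipschitz functions $f:\mathbb R^d\to[-1,1]$. Fix $p\in\{1,2\}$. For a distribution $\mathcal D$ on $\mathbb R^d\times[-1,1]$, write $\mathcal L_{\mathcal D}(h)=\mathbb E_{(x,y)\sim\mathcal D}|y-h(x)|^p$. No assumption is made on how the labels are generated.

**Definition 1.1 (Agnostic Lipschitz Regression).** The learner is given $L,\epsilon,\delta$ and i.i.d. examples from $\mathcal D$. With probability at least $1-\delta$, it must output a hypothesis $h$ satisfying $\mathcal L_{\mathcal D}(h)\le\inf_{f\in\mathcal F_L}\mathcal L_{\mathcal D}(f)+\epsilon$.

### 1.1 Our Results

Throughout, $d\ge2$, $L\ge1$ and $\epsilon\le1/4$.

**Theorem 1.2.** *There is an algorithm that solves agnostic Lipschitz regression for every $\mathcal D$ whose marginal has a log-concave density and satisfies $\mathbb E[xx^\top]\preceq I$. Its time and sample complexity are $d^{\mathrm{poly}(L,\log d,1/\epsilon)}\log(1/\delta)$.*

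Table 1 lists the theorem together with its consequences and our sharper bounds for strongly log-concave marginals.

| Benchmark class | Runtime ($\alpha$-strongly log-concave) | Runtime (log-concave) |
|---|---|---|
| All $L$-Lipschitz functions | $d^{O(L^2\log(1/\epsilon)/(\alpha\epsilon^2))}$ | $d^{\mathrm{poly}(L,\log d,1/\epsilon)}$ |
| All Boolean functions, $\tau$-smoothed | $d^{O(\log(1/\epsilon)/(\alpha\tau^2))}$ | $d^{\mathrm{poly}(1/\tau,\log d,1/\epsilon)}$ |
| Intersections of $k$ halfspaces | $d^{O((\beta/\alpha)\log(2k)\log(1/\epsilon)/\epsilon^2)}$ | $d^{\mathrm{poly}(\beta,\log k,\log d,1/\epsilon)}$ |

*Table 1. Here $\alpha,\tau\le1$, and the right column assumes $\mathbb E[xx^\top]\preceq I$. In the second row the benchmark is $\inf_c\Pr[c(x+\tau G)\ne y]$, where $G$ is standard Gaussian and $c$ ranges over all measurable Boolean functions. The last row also assumes a density $e^{-V}$ with $V\in C^2(\mathbb R^d)$ and $\nabla^2V\preceq\beta I$. See Corollaries 3.6 and 4.5.*

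The first row includes every neural network with Lipschitz constant at most $L$, whatever its architecture. The second removes the assumption of low intrinsic dimension from smoothed agnostic learning [CKKMS24, KW25] for these marginals. The third gives quasi-polynomial time for polynomially many halfspaces.

The right column uses the recent log-Sobolev theorem of [OAI26], stated as Fact 2.3. The middle column does not. The exponent must grow polynomially with $1/\epsilon$ even for the Gaussian [BK25b]. We do not know whether its dependence on $\log d$ can be removed.

### 1.2 Our Techniques

**Reweighting and Spectral Transfer.** We build on two ideas from the work of Chandrasekaran, Klivans, Lee and Stavropoulos on learning with distribution shift [CKLS25]. The first is that a polynomial need only be accurate on the bulk of a distribution, provided that a moment test controls the remainder. The second is that error bounds pass from one distribution to another when their feature covariance matrices satisfy a *multiplicative* spectral inequality.

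In our setting the learner creates the shift. It multiplies the marginal by a data-dependent weight $e^{-W}$ until the result $\nu$ has subgaussian moments up to some order $\ell$. Very little mass is lost, and $\nu$ stays log-concave because $W$ is convex.

The test examines only finitely many moments. We show that it nevertheless forces $\nu$ to be exponentially close to a log-concave measure $\nu^*$ that is subgaussian at all orders. The algorithm never computes $\nu^*$. It serves as the reference distribution, and a spectral inequality carries polynomial approximations from $\nu^*$ to $\nu$.

**Polynomial Approximation via the Heat Flow.** It remains to approximate Lipschitz functions under a subgaussian log-concave measure. By duality, it suffices to show that Gaussian noise quickly destroys any function $g$ orthogonal to the polynomials of degree $j$. The relevant quantity is
$$U(s)=\big\|\,\mathbb E[g(X)\mid X+\sqrt sG]\,\big\|_2^2 .$$
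Orthogonality gives $U(s)=O(s^{-j-1})$ as $s\to\infty$, with a constant that we cannot control. The *exponent* $-sU'/U$ does not see this constant. We follow the exponent back from infinity, using a differential inequality whose only error term involves the covariance of $X$ given its noisy version.

### 1.3 Related Work

**Agnostic Learning.** The Gaussian theory is due to [KKMS08, KOS08], with nearly optimal degree bounds in [PSW26]. For Lipschitz networks with $k$ first-layer neurons, [CKLS25] obtain an exponent polynomial in $k$ under strictly subexponential marginals, even with distribution shift. For subexponential marginals, the smoothed learner of [KW25] has an exponent that is exponential in $k$. Plain polynomial regression has a real obstacle here: under the Laplace distribution, approximating a univariate Lipschitz function can require degree $e^{\Omega(1/\epsilon)}$ (see [BK25a]).

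**Heat Flow and Log-Concavity.** The derivative identities behind Lemma 3.2, and the monotonicity of $-U'/U$, are due to Klartag and Putterman [KP23]. We add the connection to polynomial degree and the weighted covariance bound of Lemma 3.3. The third-moment estimate in its proof is standard in stochastic localization [Eld13]. Lemma 4.1 applies the forward–backward decomposition of [LZ88] to the Markov chain of [LST21]. It is close in spirit to the Gaussian comparison of [EL14].

**Moment Filters.** Sum-of-squares moment tests and iterative filtering are standard in robust statistics [KSS18, DK23]. We use an exponential filter because it preserves log-concavity.

## 2 Preliminaries

We write $\mathcal P_j$ for the polynomials of degree at most $j$, $|\cdot|$ for the Euclidean norm, and $\|\cdot\|_F$ for the Frobenius norm. The vector $G$ is standard Gaussian. The letters $c,C,C_0,C_1$ denote positive absolute constants, and $c$ and $C$ may change between occurrences.

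**Distributional Assumptions.** A density $e^{-V}$, with $V$ allowed to be $+\infty$, is *log-concave* if $V$ is convex. It is *$\alpha$-strongly log-concave* if $V-\alpha|x|^2/2$ is convex. A measure has *Poincaré constant* $\kappa$ if $\mathrm{Var}\,\varphi\le\kappa\,\mathbb E|\nabla\varphi|^2$ for all Lipschitz $\varphi$. It has *log-Sobolev constant* $\Lambda$ if $\mathrm{Ent}(\varphi^2)\le\Lambda\,\mathbb E|\nabla\varphi|^2$ for all such $\varphi$. We use these terms for any valid upper bound.

**Fact 2.1 ([BL76, BL96]).** *An $\alpha$-strongly log-concave measure has Poincaré constant $1/\alpha$. It also satisfies $\mathbb E|\varphi-\mathbb E\varphi|\le C\alpha^{-1/2}\,\mathbb E|\nabla\varphi|$.*

**Fact 2.2.** *Let $\mu$ be log-concave on $\mathbb R^d$.*

1. *[Kla23] It has Poincaré constant $C\log(2d)\,\|\mathrm{Cov}(\mu)\|_{\mathrm{op}}$.*
2. *[Led01] If it has Poincaré constant $\kappa$ and $\varphi$ is $1$-Lipschitz, then $\Pr[\varphi\ge\mathbb E\varphi+t]\le3e^{-t/(2\sqrt\kappa)}$.*
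3. *[CW01] Every $P\in\mathcal P_j$ satisfies $\|P\|_{L^4(\mu)}\le C_0^{\,j}\|P\|_{L^2(\mu)}$, where $C_0\ge1$.*

**Fact 2.3 ([OAI26]).** *Suppose that $X$ is centered, has a log-concave density, and satisfies $\mathbb E\exp(\langle v,X\rangle^2/a^2)\le2$ for every unit vector $v$. Then its law has log-Sobolev constant $Ca^2$.*

By Jensen's inequality and translation, one may drop the centering and replace $2$ by any constant, at the cost of changing $C$.

**Regression.** The following lemma is the standard argument of [KKMS08]. We include its proof in Appendix B.

**Lemma 2.4.** *Suppose that $\mathcal D$ has a log-concave marginal, $|f|\le1$, and $\|f-P\|_p\le\epsilon$ for some $P\in\mathcal P_j$. Minimize the empirical loss over $\mathcal P_j$ on $\mathrm{poly}(d^j,1/\epsilon)$ examples, and clip the result to $[-1,1]$. With probability $0.99$, this hypothesis has loss at most $\mathcal L_{\mathcal D}(f)+O(\epsilon)$.*

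*For labels in $\{\pm1\}$, any hypothesis with values in $[-1,1]$ can be thresholded to a classifier whose error is at most half of its absolute loss, plus $\epsilon$.*

**The Gaussian Channel.** Let $\mu$ be log-concave with compact support. For $s>0$, let $Y=X+N$, where $X\sim\mu$ and $N\sim\mathcal N(0,sI)$ are independent. Define
$$T_sF(x)=\mathbb E\,F(x+N),\qquad Q_sf(y)=\mathbb E[f(X)\mid Y=y],\qquad A_s(y)=\mathrm{Cov}(X\mid Y=y).$$
The posterior law of $X$ given $Y=y$ is proportional to $e^{\langle x,y\rangle/s-|x|^2/(2s)}\mu(dx)$. It is $(1/s)$-strongly log-concave, so it has Poincaré constant $s$ and $A_s\preceq sI$. Differentiating in $y$ gives
$$\nabla Q_sf=\tfrac1s\,\mathrm{Cov}(f(X),X\mid Y).\tag{2.1}$$
If $e^{-V_s}$ is the density of $Y$, then $\nabla^2V_s=I/s-A_s/s^2\succeq0$. We write $\Delta_s=\Delta-\langle\nabla V_s,\nabla\cdot\rangle$.

## 3 Subgaussian Marginals

We first treat measures for which polynomials suffice without any reweighting. By Fact 2.3, part (b) of the next theorem applies to every compactly supported subgaussian log-concave measure.

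### 3.1 Polynomial Approximation via the Heat Flow

**Theorem 3.1 (Decay of High-Degree Functions).** *Let $\mu$ be log-concave with compact support. Let $g$ be bounded and orthogonal to $\mathcal P_j$ in $L^2(\mu)$, and put $U(s)=\mathbb E[(Q_sg)(Y)^2]$.*

*(a) If $\mu$ is $\alpha$-strongly log-concave, then for all $s>0$,*
$$U(s)\le(1+\alpha s)^{-(j+1)}\|g\|_2^2 .$$

*(b) If $\mu$ has log-Sobolev constant $\Lambda$ and $j+1\ge C\log^2(2d)$, then for $0<s\le\Lambda$,*
$$U(s)\le\exp\Big(-\frac{c\,s\sqrt{j+1}}{\Lambda\log(2d)}\Big)\|g\|_2^2 .$$

The rate in (a) is exactly that of the Hermite polynomials of degree $j+1$ under $\mathcal N(0,I/\alpha)$. The proof has two ingredients.

**Following the decay exponent.** Assume $g\neq0$, and write $u=Q_sg$. Taking expectations over $Y$, define the following functions of $s$:
$$\mathcal E=\mathbb E|\nabla u|^2,\qquad J=\mathbb E\langle A_s\nabla u,\nabla u\rangle,\qquad H=\mathbb E(\Delta_su)^2,\qquad R=\mathcal E/U,\qquad r=sR .$$

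**Lemma 3.2.** *The functions $U$ and $\mathcal E$ are positive, and the following hold.*

1. *$U'=-\mathcal E$. Consequently $U(s)\le\|g\|_2^2\exp\big(-\int_0^sR\big)$.*
2. *$H/U\ge R^2$, $\ H\ge\mathbb E\|\nabla^2u\|_F^2$, and*
$$r'=-s\Big(\frac HU-R^2\Big)+\frac{J}{sU}.\tag{3.1}$$
3. *$\limsup_{s\to\infty}r(s)\ge j+1$.*

The proof is a direct computation, given in Appendix A.

**Controlling the posterior covariance.** To use (3.1), we must bound $J$. Under strong log-concavity there is a pointwise bound on $A_s$. In general $A_s$ may be large at some points, and we need to show that a smooth function cannot concentrate on them.

**Lemma 3.3 (Weighted Covariance Bound).** *Let $\mu$ be log-concave with compact support and log-Sobolev constant $\Lambda$. Put $M=C_1\Lambda\log^2(2d)$, for a sufficiently large constant $C_1$. For every $s>0$ and every bounded Lipschitz $F$,*
$$\mathbb E\big[F(Y)^2\,\|A_s(Y)\|_{\mathrm{op}}\big]\le M\big(\mathbb EF(Y)^2+\Lambda\,\mathbb E|\nabla F(Y)|^2\big).$$

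The idea is that the top eigenspace of $A_s(X+N)$ varies slowly with $X$. It is therefore essentially determined by the noise $N$, which is independent of $X$.

*Proof.* Translate $\mu$ so that it is centered, and write $A=A_s$.

*Step 1: a consequence of the log-Sobolev inequality.* Let $\Gamma$ be a smooth map into a Euclidean space, with $\mathbb E_\mu\Gamma=0$ and $\sum_i|\partial_i\Gamma|^2\le b^2$ everywhere. We claim that every Lipschitz $\varphi$ satisfies
$$\mathbb E_\mu[\varphi^2|\Gamma|^2]\le C\Lambda b^2\big(\mathbb E_\mu\varphi^2+\Lambda\,\mathbb E_\mu|\nabla\varphi|^2\big).\tag{3.2}$$
The log-Sobolev inequality implies the Poincaré inequality, so $\mathbb E|\Gamma|^2\le\Lambda b^2$. The function $|\Gamma|$ is $b$-Lipschitz, so Herbst's argument [Led01] gives $\mathbb Ee^{\psi}\le e$ for $\psi=|\Gamma|^2/(C\Lambda b^2)$. Now (3.2) follows from the entropy inequality
$$\mathbb E[\varphi^2\psi]\le\mathrm{Ent}(\varphi^2)+\mathbb E\varphi^2\cdot\log\mathbb Ee^\psi .$$

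*Step 2: a smooth proxy for the top eigenspace.* Let $q=\lceil\log(2d)\rceil$, so that $d^{1/(2q)}\le2$. Define $B(y)=A(y)^q/\|A(y)^q\|_F$. By the power mean inequality,
$$\mathrm{tr}(BAB)=\frac{\mathrm{tr}A^{2q+1}}{\mathrm{tr}A^{2q}}\ge\Big(\frac{\mathrm{tr}A^{2q}}{d}\Big)^{1/(2q)}\ge\tfrac12\|A\|_{\mathrm{op}}.\tag{3.3}$$

We next bound the derivative of $B$. Fix $y$, take expectations under the posterior, and let $\xi=X-\mathbb E[X\mid Y=y]$. Then $\partial_iA=S_i/s$, where $S_i=\mathbb E[\xi_i\xi\xi^\top]$. Let $e_a$ be orthonormal eigenvectors of $A$, with eigenvalues $\lambda_a$. For symmetric $D$ with $\|D\|_F=1$, the posterior Poincaré inequality gives $\mathrm{Var}(\xi^\top D\xi)\le4s\|A\|_{\mathrm{op}}$. Hence, by Cauchy–Schwarz,
$$\sum_i|S_ie_a|^2=\big\|\mathbb E[\langle e_a,\xi\rangle\xi\xi^\top]\big\|_F^2=\sup_D\mathrm{Cov}\big(\langle e_a,\xi\rangle,\xi^\top D\xi\big)^2\le4s\lambda_a\|A\|_{\mathrm{op}}.$$

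In this eigenbasis, the $(a,a')$ entry of $\partial_i(A^q)$ is the corresponding entry of $S_i/s$ multiplied by $\sum_{t=0}^{q-1}\lambda_a^t\lambda_{a'}^{q-1-t}$. The square of this multiplier is at most $q^2(\lambda_a^{2q-2}+\lambda_{a'}^{2q-2})$. Therefore
$$\sum_i\|\partial_i(A^q)\|_F^2\le\frac{8q^2}{s}\|A\|_{\mathrm{op}}\,\mathrm{tr}A^{2q-1}\le\frac{16q^2}{s}\,\mathrm{tr}A^{2q},$$
where the last step is Hölder's inequality. The normalization map $Z\mapsto Z/\|Z\|_F$ has derivative of norm at most $1/\|Z\|_F$. It follows that
$$\sum_i\|\partial_iB\|_F^2\le16q^2/s.\tag{3.4}$$

*Step 3: replacing $B$ by a function of the noise.* Put $\bar B(z)=\int B(x+z)\,\mu(dx)$. Then $\|\bar B\|_F\le1$, and $\bar B$ also satisfies (3.4). Given $Y=y$, write
$$B(y)X=\bar B(N)X+\Psi_y(X),\qquad\Psi_y(x)=\big(B(y)-\bar B(y-x)\big)x .$$
The total conditional variance of the left side is $\mathrm{tr}(BAB)$. The derivative $\partial_i\Psi_y(x)$ is the sum of the $i$th column of $B(y)-\bar B(y-x)$ and the vector $(\partial_i\bar B)(y-x)\,x$. Applying the posterior Poincaré inequality to each coordinate of $\Psi_y$ gives
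$$\mathrm{tr}(BAB)(Y)\le\mathbb E\big[\,2|\Gamma_1|^2+4s|\Gamma_2|^2+4s|\Gamma_3|^2\ \big|\ Y\big],$$
where $|\cdot|$ denotes the Frobenius norm for matrices and
$$\Gamma_1=\bar B(N)X,\qquad\Gamma_2=B(X+N)-\bar B(N),\qquad\Gamma_3=\big(\partial_i\bar B(N)X\big)_{i\le d}.$$

Multiply by $F(Y)^2$ and take expectations, this time conditioning on $N$. Given $N$, the vector $X$ has law $\mu$, and each $\Gamma_t$ is a mean-zero function of $X$. These functions satisfy the hypothesis of (3.2) with $b^2=1$, $16q^2/s$ and $16q^2/s$, respectively. Apply (3.2) with $\varphi(x)=F(x+N)$ and average over $N$. The factors of $s$ cancel, leaving
$$\mathbb E[F^2\,\mathrm{tr}(BAB)]\le C\Lambda q^2\big(\mathbb EF^2+\Lambda\,\mathbb E|\nabla F|^2\big).$$
Together with (3.3), this proves the lemma. ∎

*Proof of Theorem 3.1.* **(a)** The posterior is $(\alpha+1/s)$-strongly log-concave, so $J\le s\mathcal E/(1+\alpha s)$. By (3.1),
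$$r'\le\frac{r}{s(1+\alpha s)}.$$
This says that $r(s)(1+\alpha s)/s=(1+\alpha s)R(s)$ is nonincreasing. By Lemma 3.2(3), its limit at infinity is at least $\alpha(j+1)$. Thus $R(s)\ge\alpha(j+1)/(1+\alpha s)$ for all $s$, and Lemma 3.2(1) gives the claim.

**(b)** The bound $A_s\preceq sI$ and (3.1) give $r'\le R$. Since $r'=R+sR'$, the function $R$ is nonincreasing. It is therefore enough to bound $R$ from below at a single point $s_0\ge\Lambda$.

Apply Lemma 3.3 to $F=|\nabla u|$. This function is bounded and Lipschitz, with $|\nabla F|\le\|\nabla^2u\|_F$. We obtain $J\le M(\mathcal E+\Lambda H)$. For $s\ge\sqrt{M\Lambda}$, equation (3.1) then gives
$$r'\le-\Big(s-\frac{M\Lambda}s\Big)\Big(\frac HU-R^2\Big)+\frac Ms(R+\Lambda R^2)\le\frac{Mr}{s^2}+\frac{M\Lambda r^2}{s^3}.$$
Consequently $(e^{-M/s}/r)'\ge-M\Lambda/s^3$.

Let $s_0=\sqrt{M\Lambda(j+1)}$. The assumption on $j$ ensures that $s_0\ge M\ge\Lambda$. Integrate from $s_0$ to infinity along a sequence provided by Lemma 3.2(3). This gives
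$$\frac{e^{-M/s_0}}{r(s_0)}\le\frac1{j+1}+\frac{M\Lambda}{2s_0^2}=\frac{3}{2(j+1)}.$$
Hence
$$R(s_0)\ge\frac{j+1}{5s_0}\ge\frac{c\sqrt{j+1}}{\Lambda\log(2d)},$$
and Lemma 3.2(1) completes the proof. ∎

### 3.2 Applications

**Corollary 3.4 (Polynomial Approximation).** *Let $f$ be Lipschitz and $F$ measurable, both with values in $[-1,1]$.*

*(a) Let $\mu$ be $\alpha$-strongly log-concave. Then $T_sF$ is within $(1+\alpha s)^{-(j+1)/2}$ of $\mathcal P_j$ in $L^2(\mu)$. If $p\in\{1,2\}$ and $\|\nabla f\|_{L^p(\mu)}\le b$, then $f$ is within $\epsilon$ of $\mathcal P_j$ in $L^p(\mu)$ for some*
$$j=O\big((1+b^2/(\alpha\epsilon^2))\log(1/\epsilon)\big).$$

*(b) Let $\mu$ be log-concave with compact support and log-Sobolev constant $\Lambda$. If $f\in\mathcal F_L$, then $f$ is within $\epsilon$ of $\mathcal P_j$ in $L^2(\mu)$ whenever*
$$j\ge C\big((1+\Lambda L^2/\epsilon^2)\log(2d)\log(1/\epsilon)\big)^2 .$$

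*Proof.* First suppose that the support is compact. Let $g$ be $T_sF$ minus its orthogonal projection onto $\mathcal P_j$. Then
$$\|g\|_2^2=\mathbb E[g(X)F(Y)]=\mathbb E[Q_sg(Y)F(Y)]\le\sqrt{U(s)}.$$
Theorem 3.1 now bounds $\|g\|_2$, which is the distance from $T_sF$ to $\mathcal P_j$.

To approximate $f$, take $F=Q_sf$. Jensen's inequality and Fact 2.1, applied to the posteriors, give
$$\|f-T_sQ_sf\|_p\le\|f(X)-Q_sf(Y)\|_p\le C\sqrt s\,\|\nabla f\|_p .$$
Choose $s=c\epsilon^2/b^2$ in (a), and $s=\min\{c\epsilon^2/L^2,\Lambda\}$ in (b).

For unbounded support in (a), condition $\mu$ on growing balls, which preserves strong log-concavity. The resulting polynomials are bounded in $L^1$ on a fixed ball of positive measure. A subsequence therefore converges coefficientwise, and Fatou's lemma applies to its limit. ∎

For intersections of halfspaces we need an anti-concentration bound. The following extends Nazarov's Gaussian estimate (see [KOS08]).

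**Lemma 3.5.** *Let $\mu$ have density $e^{-V}$ with $V\in C^2(\mathbb R^d)$ and $0\preceq\nabla^2V\preceq\beta I$. Let $\chi:\mathbb R^d\to\{\pm1\}$ be an intersection of $k$ halfspaces, and put $b=\sqrt{2\beta\log(2k)}$. For every $t>0$ there is a $(2/t)$-Lipschitz function $f$ with $|f|\le1$, $\ \mathbb E|f-\chi|\le2bt$ and $\mathbb E|\nabla f|\le2b$.*

*Proof.* Write $\{\chi=1\}=\{m\le0\}$, where $m(x)=\max_i(\langle w_i,x\rangle-\theta_i)$ and the $w_i$ are unit vectors. Let $\phi(z)=\min\{1,\max\{0,z/t\}\}$ and $f=1-2\phi(m)$. It suffices to prove $\Pr[0<m<t]\le bt$.

We have $V(x-v)\le V(x)-\langle v,\nabla V(x)\rangle+\beta|v|^2/2$ and $\int e^{-V(x-v)}dx=1$. Hence $\mathbb Ee^{\langle v,\nabla V\rangle}\le e^{\beta|v|^2/2}$, and so $\mathbb E\max_i|\langle w_i,\nabla V\rangle|\le b$.

The distributional Laplacian of the convex function $m$ is nonnegative. Testing it against $\phi(m)e^{-V}$, and using $|\nabla m|=1$ almost everywhere, gives
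$$\tfrac1t\Pr[0<m<t]=\mathbb E\big[\phi'(m)|\nabla m|^2\big]\le\mathbb E\big[\phi(m)\langle\nabla V,\nabla m\rangle\big]\le b.\qquad∎$$

**Corollary 3.6.** *Polynomial regression achieves the bounds in the middle column of Table 1.*

*Proof.* Combine Corollary 3.4(a) with Lemma 2.4. For the second row, take $f=T_{\tau^2}\chi$ for a Boolean function $\chi$, and note that
$$\tfrac12\mathbb E|y-f(x)|=\Pr[\chi(x+\tau G)\ne y].$$
For the third row, take $p=1$ and the function of Lemma 3.5 with $t=\epsilon/b$. ∎

## 4 General Log-Concave Marginals

A general log-concave measure need not be subgaussian, so Section 3 does not apply to it directly. We now show how the learner can repair its tails.

### 4.1 Additional Preliminaries

The first lemma says that a log-concave vector is dominated by a Gaussian, once a small Lipschitz correction is removed.

**Lemma 4.1 (Gaussian Domination).** *Let $X$ be log-concave with compact support and Poincaré constant $\kappa$, and let $n\ge1$ be an integer. There is a $1$-Lipschitz map $\zeta:\mathbb R^d\to\mathbb R^d$ such that:*

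1. *$\mathbb E|\zeta(X)-\mathbb EX|^2\le4^{-n}\,\mathbb E|X-\mathbb EX|^2$;*
2. *$\mathbb Eh(X-\zeta(X))\le\mathbb Eh(2n\sqrt\kappa\,G)$ for every convex $h\ge0$.*

*Proof.* Take $s=\kappa$, and apply $(T_sQ_s)^n$ to each coordinate function to obtain $\zeta$.

Convolution does not increase Lipschitz constants. Neither does $Q_s$, by (2.1), Cauchy–Schwarz and the posterior Poincaré inequality. Applying this to every linear functional shows that $\zeta$ is $1$-Lipschitz.

Gaussian integration by parts gives $|\nabla T_sF(x)|^2\le s^{-1}\mathrm{Var}\,F(x+N)$. By the Poincaré inequality and the law of total variance,
$$\mathrm{Var}\,T_sF(X)\le\mathrm{Var}\,F(Y)-\mathrm{Var}\,T_sF(X).$$
Thus $T_s$ has norm at most $1/\sqrt2$ on mean-zero functions. So does its adjoint $Q_s$. Both operators preserve means, which proves (1).

For (2), start from $X_0=X$. Add Gaussian noise to $X_i$ to obtain $Y_i$, and draw $X_{i+1}$ from the posterior given $Y_i$. The pairs $(X_i,Y_i)$ and $(X_{i+1},Y_i)$ have the same law. Hence both $X_i-Y_i$ and $Y_i-X_{i+1}$ have law $\mathcal N(0,\kappa I)$.

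It follows that $X_0-X_n$ is an average of $2n$ possibly dependent vectors, each distributed as $2n\sqrt\kappa\,G$. Since $X-\zeta(X)=\mathbb E[X_0-X_n\mid X_0]$, two applications of Jensen's inequality prove (2). ∎

The second lemma analyzes the filter. We use it once in the algorithm and once more in the analysis.

**Lemma 4.2 (Exponential Filter).** *Let $\pi$ be a probability measure, and let $\mathcal H$ be a family of functions with $0\le h\le K$ on its support. Suppose there are a set $\Omega$ and a number $a\ge1$ such that*
$$\pi(\Omega)\ge1-\eta,\qquad\mathbb E_\pi[\mathbf 1_\Omega h]\le a\quad\text{for all }h\in\mathcal H.$$
*Start from $W=0$. Repeatedly choose any $h\in\mathcal H$ with $\mathbb E_\pi[e^{-W}h]\ge3a$, and add $h/K^2$ to $W$. Then at most $\eta K^2$ steps are possible, and $\mathbb E_\pi e^{-W}\ge1-2\eta$ throughout.*

*Proof.* Since $e^{-z}\le1-z+z^2/2$ for $z\ge0$, each step decreases $\mathbb Ee^{-W}$ by at least $(3a-\tfrac12)/K^2\ge2a/K^2$. Also $e^{-W}\ge\mathbf 1_\Omega(1-W)$. After $t$ steps, therefore,
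$$1-\eta-at/K^2\le\mathbb Ee^{-W}\le1-2at/K^2 .$$
This gives $at/K^2\le\eta$, and both claims follow. ∎

### 4.2 Regression via Reweighting

Let $\mu$ be the marginal in Theorem 1.2. Let $\mu_0$ be $\mu$ conditioned on the ball of radius $\varrho=\sqrt{d/\epsilon}$. By Markov's inequality this removes mass at most $\epsilon$, so $\mathbb E_{\mu_0}[xx^\top]\preceq2I$. By Fact 2.2(1), $\mu_0$ has Poincaré constant $\kappa=C\log(2d)\ge1$. Set
$$n=\lceil\log_2(2d/\epsilon)\rceil,\qquad\sigma=4n\sqrt\kappa,\qquad j=\Big\lceil C\big(\sigma^2L^2\epsilon^{-2}\log(2d)\log(1/\epsilon)\big)^2\Big\rceil,$$
$$\eta=\epsilon^4C_0^{-4j}/200,\qquad\ell=\lceil\log^2(6/\eta)\rceil,\qquad K=(d\varrho)^{2\ell}.$$
Then $\sigma\ge8\sqrt\kappa$ and $\ell=O(j^2)=\mathrm{poly}(L,\log d,1/\epsilon)$.

Let $\zeta$ be the map of Lemma 4.1 for $\mu_0$ and this $n$. Since $|\mathbb E_{\mu_0}X|\le\sqrt2$, that lemma gives
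$$\mu_0(|\zeta|>3)\le\epsilon,\qquad\mathbb E_{\mu_0}|\zeta|\le3,\qquad\mathbb E_{\mu_0}h\big(2(X-\zeta(X))\big)\le\mathbb Eh(\sigma G)\tag{4.1}$$
for every convex $h\ge0$.

**The moment tests.** For $1\le m\le\ell$, consider linear functionals $\widetilde{\mathbb E}$ on forms of degree $2m$ in an auxiliary variable $v\in\mathbb R^d$. Require that $\widetilde{\mathbb E}$ be nonnegative on squares and that
$$\sigma^{2m}(2m-1)!!\;\widetilde{\mathbb E}|v|^{2m}\le1.$$
Let $\mathcal H$ consist of all the polynomials $h(x)=\widetilde{\mathbb E}\langle v,x\rangle^{2m}$ obtained in this way. We need four properties.

- **(H1)** Each $h$ is nonnegative and convex. Indeed, its second derivative in direction $w$ is $2m(2m-1)\,\widetilde{\mathbb E}\big(\langle v,x\rangle^{m-1}\langle v,w\rangle\big)^2$.
- **(H2)** Each $h$ satisfies $\mathbb Eh(\sigma G)\le1$, by the normalization.
- **(H3)** The absolute values of the coefficients of $h$ sum to at most $d^{2\ell}$, so $h\le K$ on the support of $\mu_0$. To see this, expand $|v|^{2m}$ as a sum of squared monomials. Cauchy–Schwarz then shows that $|\widetilde{\mathbb E}|\le1$ on every monomial.
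- **(H4)** For every unit vector $v$ and every $m\le\ell$, the family contains $\langle v,x\rangle^{2m}/(\sigma^{2m}(2m-1)!!)$.

> **Algorithm 1: Lipschitz Regression via Reweighting**
>
> **Input:** $L$, $\epsilon$, and sample access to $\mathcal D$.
>
> 1. Set $W=0$. Repeat the following at most $K^2+1$ times.
>    - From fresh examples, estimate every moment $\mathbb E_{\mu_0}[e^{-W}x^\gamma]$ of degree at most $2\ell$ to within $1/(2d^{2\ell})$.
>    - Find $h\in\mathcal H$ that maximizes the resulting estimate of $\mathbb E_{\mu_0}[e^{-W}h]$, up to additive error $1/2$.
>    - If the estimate for this $h$ is at most $7$, leave the loop. Otherwise add $h/K^2$ to $W$.
> 2. Draw fresh labeled examples, keeping each with probability $e^{-W(x)}\mathbf 1\{|x|\le\varrho\}$.
> 3. Minimize the empirical loss over $\mathcal P_j$ on the retained examples. Output the minimizer clipped to $[-1,1]$.

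**Lemma 4.3 (The Test Is Passed).** *If all estimates have the stated accuracy, the loop is left with $\mathbb E_{\mu_0}e^{-W}\ge1-2\epsilon$. The probability measure $\nu\propto e^{-W}\mu_0$ is log-concave, satisfies $\nu\le2\mu_0$, and obeys*
$$\mathbb E_\nu\langle v,X\rangle^{2m}\le16\,\sigma^{2m}(2m-1)!!\qquad\text{for all }|v|=1,\ m\le\ell.\tag{4.2}$$

*Proof.* Let $h\in\mathcal H$. The mean of $\sigma G$ conditioned on the halfspace $\{\langle w,G\rangle\ge0\}$, for a unit vector $w$, is $\sigma\sqrt{2/\pi}\,w$. By (H1), (H2) and Jensen's inequality, $h\le2$ at every such point. By convexity, $h\le2$ on the ball of radius $\sigma\sqrt{2/\pi}\ge6$.

Take $\Omega=\{|\zeta|\le3\}$. We have
$$h(X)\le\tfrac12h\big(2(X-\zeta(X))\big)+\tfrac12h\big(2\zeta(X)\big).$$
By (4.1), $\mu_0(\Omega)\ge1-\epsilon$ and $\mathbb E_{\mu_0}[\mathbf 1_\Omega h]\le2$.

By (H3), the estimate of $\mathbb E_{\mu_0}[e^{-W}h]$ is accurate to within $1/2$ for all $h\in\mathcal H$ at once. Every update thus has $\mathbb E_{\mu_0}[e^{-W}h]\ge6$. Lemma 4.2, with $a=2$, bounds the number of updates and the lost mass.

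On leaving the loop, $\mathbb E_{\mu_0}[e^{-W}h]\le8$ for all $h\in\mathcal H$. Normalization costs a factor of at most $2$, so (H4) gives (4.2). Finally, $W$ is convex and nonnegative by (H1). ∎

The next proposition is the transfer step.

**Proposition 4.4 (Approximation after Reweighting).** *Let $\nu\le2\mu_0$ be a log-concave probability measure satisfying (4.2). For every $f\in\mathcal F_L$ there is $P\in\mathcal P_j$ with $\|f-P\|_{L^2(\nu)}\le2\epsilon$.*

*Proof.* **Constructing a subgaussian reference measure.** Let $\Omega^*=\{|\zeta|\le\sigma\sqrt\ell\}$. The function $|\zeta|$ is $1$-Lipschitz, with mean at most $3$ under $\mu_0$. By Fact 2.2(2) and the choice of $\ell$,
$$\nu(\mathbb R^d\setminus\Omega^*)\le6e^{-\sqrt\ell}\le\eta.$$

Fix a unit vector $v$. The test controls the moments with $m\le\ell$, and the definition of $\Omega^*$ controls the others. Indeed, let $m>\ell$. By (4.1), the $L^{2m}(\mu_0)$ norm of $\langle v,X-\zeta(X)\rangle$ is at most $\sigma\sqrt m$. On $\Omega^*$ we also have $|\zeta|\le\sigma\sqrt m$. Therefore
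$$\mathbb E_\nu\big[\mathbf 1_{\Omega^*}\langle v,X\rangle^{2m}\big]\le2(4\sigma^2m)^m .$$
Together with (4.2), this bounds the left side by $16(11\sigma^2)^m\,m!$ for every $m\ge0$. Summing the exponential series gives
$$\mathbb E_\nu[\mathbf 1_{\Omega^*}h_v]\le32,\qquad\text{where }h_v(x)=\exp\big(\langle v,x\rangle^2/(22\sigma^2)\big).$$

The functions $h_v$ are convex and uniformly bounded on the compact support of $\nu$. Run the process of Lemma 4.2 on this family until no further step is possible. It produces a convex $W^*\ge0$ with
$$\mathbb E_\nu e^{-W^*}\ge1-2\eta,\qquad\mathbb E_\nu[e^{-W^*}h_v]\le96\quad\text{for all unit }v.$$
The probability measure $\nu^*\propto e^{-W^*}\nu$ is thus log-concave and $O(\sigma)$-subgaussian. By Fact 2.3, it has log-Sobolev constant $O(\sigma^2)$.

Let $P$ be the orthogonal projection of $f$ onto $\mathcal P_j$ in $L^2(\nu^*)$. Corollary 3.4(b) and the choice of $j$ give
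$$\|f-P\|_{L^2(\nu^*)}\le\epsilon,\qquad\|P\|_{L^2(\nu^*)}\le1.$$

**Transferring the approximation.** Write $\nu=e^{-W^*}\nu+(1-e^{-W^*})\nu$. The first part is at most $\nu^*$. The second is at most $\nu$ and has mass at most $2\eta$. By Cauchy–Schwarz, every function $\varphi$ satisfies
$$\mathbb E_\nu\varphi^2\le\mathbb E_{\nu^*}\varphi^2+\sqrt{2\eta}\,\|\varphi\|_{L^4(\nu)}^2.\tag{4.3}$$
We chose $\eta$ so that $\sqrt{2\eta}\,C_0^{2j}=\epsilon^2/10$. For polynomial $\varphi$, Fact 2.2(3) lets us absorb the last term of (4.3) into the left side. This gives the multiplicative spectral inequality
$$\mathbb E_\nu\varphi^2\le2\,\mathbb E_{\nu^*}\varphi^2\qquad\text{for all }\varphi\in\mathcal P_j .$$
In particular, $\|P\|_{L^4(\nu)}\le\sqrt2\,C_0^{\,j}$, and so $\|f-P\|_{L^4(\nu)}^2\le6C_0^{2j}$. Applying (4.3) to $\varphi=f-P$ yields $\mathbb E_\nu(f-P)^2\le\epsilon^2+0.6\,\epsilon^2$. ∎

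*Proof of Theorem 1.2.* **Correctness.** By Hoeffding's inequality, $O(K^2\log K)$ fresh examples per round make all moment estimates accurate with probability $0.99$. Condition on this event.

Let $\mathcal D_\nu$ be the law of a retained labeled example. By Lemma 4.3, an example is retained with probability at least $1-3\epsilon$. Hence $\mathcal D_\nu$ is within $3\epsilon$ of $\mathcal D$ in total variation, and its marginal is $\nu$.

Choose $f\in\mathcal F_L$ whose loss on $\mathcal D$ is within $\epsilon$ of the infimum. By Proposition 4.4 and Lemma 2.4, the output $\hat h$ satisfies
$$\mathcal L_{\mathcal D_\nu}(\hat h)\le\mathcal L_{\mathcal D_\nu}(f)+O(\epsilon)$$
with probability $0.99$. Both functions have loss at most $4$ pointwise, so the same inequality holds under $\mathcal D$ with a larger constant.

Rescale $\epsilon$. Repeating the algorithm $O(\log(1/\delta))$ times and selecting a hypothesis on a validation sample gives confidence $1-\delta$.

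**Runtime.** Each round solves $\ell$ semidefinite programs of size $d^{O(\ell)}$. Their feasible regions are bounded by (H3), and a small multiple of Gaussian expectation is strictly feasible. They can therefore be solved to the required accuracy in time $\mathrm{poly}(K,\ell^\ell)$. The function $W$ is a polynomial of degree at most $2\ell$, so it can be stored and evaluated within the same bound. There are at most $K^2+1$ rounds, and the final regression takes time $\mathrm{poly}(d^j,1/\epsilon)$. The total is
$$\exp\big(O(\ell\log(d\ell/\epsilon))\big)=d^{\mathrm{poly}(L,\log d,1/\epsilon)}.\qquad∎$$

### 4.3 Applications

**Corollary 4.5.** *Algorithm 1, followed by thresholding in the Boolean cases, achieves the bounds in the right column of Table 1.*

*Proof.* The first row is Theorem 1.2. For the other two, run the algorithm with $p=1$ and threshold its output as in Lemma 2.4.

For every Boolean $\chi$, the function $T_{\tau^2}\chi$ belongs to $\mathcal F_{1/\tau}$. Half of its absolute loss is the smoothed error of $\chi$. This proves the second row.

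For an intersection of $k$ halfspaces, Lemma 3.5 with $t=\epsilon/b$ supplies a function in $\mathcal F_L$ at $L^1$ distance at most $2\epsilon$, with $L=O\big(1+\sqrt{\beta\log(2k)}/\epsilon\big)$. This proves the third row. ∎

## Appendix A: Proof of Lemma 3.2

Let $\rho_s=e^{-V_s}$. The functions $\rho_s$ and $u\rho_s$ are the convolutions of $\mu$ and $g\mu$ with $\mathcal N(0,sI)$. Gaussian convolution is injective, so $u\ne0$. Since $u$ has mean zero, it is nonconstant. Thus $U>0$ and $\mathcal E>0$.

The spatial derivatives of $u$ are posterior cumulants of bounded variables, multiplied by powers of $1/s$. They are bounded, locally uniformly in $s$. Also, $\nabla V_s$ grows at most linearly and $\rho_s$ has Gaussian tails. This justifies the differentiations and integrations by parts below.

**Parts 1 and 2.** Both $\rho_s$ and $u\rho_s$ solve the heat equation with generator $\frac12\Delta$. Hence
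$$\partial_su=\Box u,\qquad\text{where }\Box=\tfrac12\Delta-\langle\nabla V_s,\nabla\cdot\rangle .$$
For a time-dependent function $\varphi$, integration by parts gives
$$\frac d{ds}\int\varphi\,\rho_s=\int(\partial_s-\Box)\varphi\;\rho_s .$$
Direct differentiation shows that
$$(\partial_s-\Box)u^2=-|\nabla u|^2,\qquad(\partial_s-\Box)|\nabla u|^2=-\|\nabla^2u\|_F^2-2\langle\nabla^2V_s\nabla u,\nabla u\rangle .$$
The first identity gives $U'=-\mathcal E$. Since $U(s)\le\|g\|_2^2$ for every $s>0$, part 1 follows.

Bochner's identity reads
$$H=\mathbb E\|\nabla^2u\|_F^2+\mathbb E\langle\nabla^2V_s\nabla u,\nabla u\rangle .$$
As $\nabla^2V_s\succeq0$, we get $H\ge\mathbb E\|\nabla^2u\|_F^2$. Moreover, $\mathcal E=-\mathbb E[u\,\Delta_su]\le\sqrt{UH}$, which gives $H/U\ge R^2$.

Combining the second identity with Bochner's identity and $\nabla^2V_s=I/s-A_s/s^2$ gives
$$\mathcal E'=-H-\mathcal E/s+J/s^2 .$$
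Substituting this into $r'=R+s(\mathcal E'/U+R^2)$ proves (3.1).

**Part 3.** Put $t=s^{-1/2}$, and for a bounded function $\varphi$ define
$$a_\varphi(t,z)=\int\varphi(x)\,e^{t\langle z,x\rangle-t^2|x|^2/2}\,\mu(dx).$$
The substitution $y=\sqrt s\,z$ shows that
$$U(s)=\mathbb E\big[a_g(t,G)^2/a_1(t,G)\big].$$
The $i$th derivative of the exponential at $t=0$ is a polynomial of degree at most $i$ in $x$. By orthogonality, $a_g(\cdot,z)$ and its first $j$ derivatives vanish at zero.

Since $\mu$ has compact support, there is a number $D$, depending on $\mu$, $g$ and $j$, such that for $0\le t\le1$,
$$|\partial_t^{j+1}a_g(t,z)|\le De^{D|z|},\qquad1/a_1(t,z)\le De^{D|z|}.$$
Taylor's theorem now gives $U(s)=O(s^{-(j+1)})$.

Suppose that $r(s)\le r_0<j+1$ for all large $s$. Then $U'/U=-r/s$ would imply $U(s)=\Omega(s^{-r_0})$, a contradiction. ∎

## Appendix B: Proof of Lemma 2.4

We have $\|P\|_p\le2$. Fact 2.2(3) and Hölder's inequality give $\|P\|_4\le2C_0^{3j}$. By Chebyshev's inequality, $C_0^{O(j)}/\epsilon^2$ examples ensure, with probability $0.995$, that the empirical loss of $P$ is at most
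$$\mathcal L_{\mathcal D}(P)+\epsilon\le\mathcal L_{\mathcal D}(f)+O(\epsilon).$$
The empirical minimizer does at least as well. Clipping cannot increase its loss, because the labels lie in $[-1,1]$.

Clipped polynomials form a bounded class of pseudo-dimension at most $\dim\mathcal P_j$. With $\mathrm{poly}(d^j,1/\epsilon)$ examples, their empirical and population losses therefore agree to within $\epsilon$, uniformly, with probability $0.995$. The minimization is a linear program for $p=1$ and a least squares problem for $p=2$.

Finally, let $y\in\{\pm1\}$ and $|h|\le1$. If $\theta$ is uniform on $[-1,1]$, then
$$\Pr[\mathrm{sign}(h(x)-\theta)\ne y]=\tfrac12\,\mathbb E|y-h(x)|.$$
Some threshold achieves at most this error. Thresholds form a class of VC dimension one, so $O(1/\epsilon^2)$ fresh examples suffice to find one within $\epsilon$ of the best, with probability $0.99$. ∎
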